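# Well-posedness of the stochastic heat equation on the line with arbitrary locally Lipschitz coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove strong existence and pathwise uniqueness for
$$\partial_tu=\tfrac12\partial_x^2u+b(t,x,u)+\sigma(t,x,u)\dot W$$
on the real line, with bounded measurable initial data and coefficients that are merely locally Lipschitz in $u$. The local Lipschitz constants may grow arbitrarily fast, and $\sigma$ may vanish. For coefficients of linear growth this settles the long-standing conjecture recorded by Foondun, Khoshnevisan and Nualart. We also allow $b=O(|u|\log|u|)$ and $\sigma=o(|u|(\log|u|)^{1/4})$, which extends the Dalang–Khoshnevisan–Zhang theorem from an interval to the line. The result fails for initial data that tend to infinity, however slowly.

## 1. Introduction

Let $\dot W$ be space-time white noise on a filtered probability space satisfying the usual conditions. Fix an arbitrary $T>0$ and consider
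$$\partial_tu=\tfrac12\partial_x^2u+b(t,x,u)+\sigma(t,x,u)\dot W\quad\text{on }(0,T]\times\mathbb R,\qquad u(0,\cdot)=u_0. \tag{1.1}$$

On a bounded interval, locally Lipschitz coefficients of linear growth are handled by stopping when the supremum of the solution becomes large. On the line, that supremum is typically infinite at every positive time. Foondun, Khoshnevisan and Nualart [FKN1] write that it "has been widely believed for a long time" that (1.1) is nevertheless well posed for such coefficients; see also [GN]. We prove this.

### Previous results

Write $\mathrm{Lip}_n$ for the Lipschitz constant in $u$ on $[-n,n]$. The globally Lipschitz case is classical [W, Sh]. The main results beyond it are as follows.

* **Slowly growing Lipschitz constants.** [FKN1] treats coefficients of linear growth with $\mathrm{Lip}_n\sigma=o((\log n)^{3/8})$, or $o(\sqrt n)$ if $\sigma$ is bounded, and $\mathrm{Lip}_nb=O((\mathrm{Lip}_n\sigma)^4)$.
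* **Global conditions on the drift.** Mytnik and Perkins [MP] allow $\sigma$ to be locally Hölder of order above $3/4$, with polynomially growing constants. Li, Xiong and Yang [LXY] reach the order $3/4$. Both require $b$ to be globally Lipschitz. Salins [S1] treats one-sided Lipschitz $b$ with globally Lipschitz $\sigma$.
* **Drifts dominated by the noise.** Irregular drifts are allowed when $\sigma$ is nondegenerate [GP, G], or when $b/\sigma$ is square integrable along solutions [MN].
* **Superlinear growth.** Dalang, Khoshnevisan and Zhang [DKZ] treat the growth rates in our abstract on $[0,1]$. On $\mathbb R$, Shang and Zhang [SZ] require $\sigma$ bounded and Lipschitz, and $b$ log-Lipschitz with constants $O(\log n)$. Salins [S2] requires additive noise. The papers [CH, CFHS] require $b(0)=\sigma(0)=0$ and $u_0\in L^p\cap L^\infty$, which makes the solution bounded. In their special settings, [S2, CFHS] allow somewhat faster growth than we do.

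None of these covers, for example, $b(u)=\sin(e^u)$, $\sigma(u)=u$, $u_0\equiv1$.

### Results

The coefficients $b,\sigma:[0,T]\times\mathbb R^2\to\mathbb R$ are deterministic and Borel. We often suppress the variables $(t,x)$. The following bounds are assumed uniformly in $(t,x)$.

**(H1)** For each $n>0$, both $b$ and $\sigma$ are Lipschitz in $u\in[-n,n]$, with some constant $L_n<\infty$.

**(H2)** $|b(u)|\le A(1+|u|)\log(e+|u|)$ and $|\sigma(u)|\le(1+|u|)\varsigma(|u|)$, where $\varsigma$ is nondecreasing and $\varsigma(\xi)=o((\log\xi)^{1/4})$ as $\xi\to\infty$.

Let $p_t$ and $P_t$ be the kernel and semigroup of $\frac12\partial_x^2$, and put
$$J(f,g)(t,x)=\int_0^t\!\!\int_{\mathbb R} p_{t-s}(x-y)\big[f(s,y)\,dy\,ds+g(s,y)\,W(ds\,dy)\big].$$
A *solution* is a predictable field $u$ satisfying $u=P_tu_0+J(b(u),\sigma(u))$ such that, almost surely, $u-P_tu_0$ is continuous on $[0,T]\times\mathbb R$ and $u$ is *tempered*:
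$$\sup_{t\le T,\,x\in\mathbb R}e^{-\varepsilon|x|}|u(t,x)|<\infty\quad\text{for all }\varepsilon>0.$$
By Lemma 2.1, this class contains a version of every random field solution with bounded moments, the class used in [FKN1].

**Theorem 1.** *Assume (H1) and (H2), and let $u_0$ be deterministic, bounded and measurable. Then (1.1) has a solution $u$ adapted to the filtration of the noise, and any two solutions driven by the same noise are indistinguishable. For every $k\ge1$,*
$$\sup_{x}\ \mathbb E\sup_{t\le T,\,|y-x|\le1}|u(t,y)|^k<\infty .$$
*Moreover, let $\pi_N$ be the projection onto $[-N,N]$, and let $u_N$ solve (1.1) with coefficients $b(\pi_N\,\cdot)$ and $\sigma(\pi_N\,\cdot)$. Then $\sup_{t\le T,\,x}\mathbb E|u_N(t,x)-u(t,x)|^k\to0$.*

Theorem 1 follows from a locality theorem. We call $T,A,\varsigma,(L_n)$ and $\|u_0\|_\infty$ *the data*, and write $\|\cdot\|_k$ for the norm of $L^k(\mathbb P)$. Let $\mathcal U_R$ be the set of all solutions, with initial value $u_0$ and noise $W$, of all equations whose coefficients satisfy (H2) with the given $A,\varsigma$ and agree with $(b,\sigma)$ on $\{|x|\le R,\ |u|\le R\}$.

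**Theorem 2.** *Under the assumptions of Theorem 1, for every $k\ge1$,*
$$\sup_{u,u'\in\mathcal U_R}\ \sup_{t\le T,\ |x|\le R/2}\|u(t,x)-u'(t,x)\|_k\longrightarrow0\qquad(R\to\infty),$$
*at a rate depending only on $k$ and the data.*

The logarithm in the bound on $b$ cannot be replaced by $\log^{1+\varepsilon}$, because solutions may then blow up instantaneously [FKN2]. The assumption on $u_0$ is sharp in the following sense.

**Proposition 3.** *Let $u_0\ge0$ be any continuous function of subexponential growth with $u_0(x)\to\infty$ as $x\to+\infty$. There is a bounded $b(t,x,u)$ satisfying (H1) for which (1.1), with $\sigma=0$, has two different solutions.*

### Method

Near the peaks of a solution we have no control of the Lipschitz constants. There we use only the *sign* of a difference of solutions, which the maximum principle preserves whatever the Lipschitz constant is.

Let $u_R^\pm$ solve a truncated equation with initial values $u_0\pm\exp(-R^{1/3})$. The proof has three steps.

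1. With high probability, any given $u\in\mathcal U_R$ lies between $u_R^-$ and $u_R^+$ for $|x|\le R/2$. A violation of this order would have to enter from $|x|=R$ and cross a number of order $R$ of intervals on which the solutions stay bounded. This takes too long (Section 6).
2. Adding the drift $R^{-1}(|\sigma|\wedge1)$ to the equation for $u_R^-$ lifts it above $u_R^+$, up to a negligible error. This is true even for degenerate $\sigma$. A solution with bounded initial data can become large only near places where the noise has acted, and the extra drift produced there shields the peak (Section 7).
3. By Girsanov's theorem, the extra drift hardly changes the law. Hence $u_R^+-u_R^-\to0$ (Section 8).

Several ideas are borrowed. Combining comparison with Girsanov's theorem goes back to Gyöngy and Pardoux [GP], and propagating positivity in short time steps to Mueller [M]. Section 4 uses improved regularity near zeros, in the spirit of [MPS]. Section 3 combines truncation as in [DKZ] with time-dependent weights as in [HL, SZ].

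## 2. Conventions and standard facts

Put $\mathcal H=\partial_t-\frac12\partial_x^2$ and $d((t,x),(t',x'))=|t-t'|^{1/2}+|x-x'|$. A function is *caloric* if $\mathcal H$ annihilates it.

Throughout, $R$ is a sufficiently large integer and $\Sigma=[0,T]\times[-3R,3R]$. A statement holds *with overwhelming probability* (w.o.p.) if it holds outside an event of probability at most $C_pR^{-p}$ for every $p$. Here $C_p$ may depend on the data and on explicitly fixed parameters. Polynomially many such statements, with uniform constants, hold simultaneously w.o.p.

A predictable field $f$ is *moderate* if $\sup_{t,x}\|f(t,x)\|_k<\infty$ for all $k$. A family is *uniformly moderate* if these bounds are uniform.

We use the classical Lipschitz theory [W, DS]. Suppose the coefficients are predictable, uniformly Lipschitz in the unknown, and uniformly bounded at zero, and the initial value is bounded. Then Picard iteration gives a unique moderate solution, with moment bounds depending only on these constants and $T$. For deterministic coefficients, the solution is adapted to the noise and unique in law.

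**Lemma 2.1.** *Let $f,g$ be predictable and $J=J(f,g)$.*

*(a) Let $k\ge40$, and suppose $\|f(s,y)\|_k+\|g(s,y)\|_k\le\Theta e^{|y-x_0|}$. Then $J$ has a continuous version. Its $\frac25$-Hölder seminorm for $d$ on $[0,T]\times[x_0-2,x_0+2]$ has $L^k$ norm at most $C_{k,T}\Theta$.*

*(b) If $f,g$ are uniformly moderate and $\varepsilon>0$ is fixed, then w.o.p. both the supremum of $|J|$ and its $\frac25$-Hölder seminorm on $\Sigma$ are at most $R^\varepsilon$. In particular, $J$ is tempered when $f,g$ are moderate.*

*(c) If $f,g$ are moderate and vanish outside a deterministic compact set, then almost surely*
$$\liminf_{a\to\infty}\ \sup_{t\le T}\big(|J(t,a)|+|J(t,-a)|\big)=0.$$

*(d) If $f,g$ are moderate, then almost surely the following hold in the sense of distributions: $\mathcal HJ(f,0)=f$, and $\mathcal HJ(0,g)=0$ on every open subset of $(0,T)\times\mathbb R$ on which $g=0$ a.e.*

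*Proof.* (a) Take $x_0=0$, and set $p_t=0$ for $t\le0$. For $|x|,|x'|\le2$,
$$\int_0^T\!\!\int\big(p_{t-s}(x-y)-p_{t'-s}(x'-y)\big)^2e^{4|y|}\,dy\,ds\le C\,d((t,x),(t',x')).$$
On $|y|\le3$ this is the usual estimate [Sh, Lemma 6.2]. On $|y|>3$ the derivatives of the kernel have Gaussian decay in $y$. The Burkholder–Davis–Gundy (BDG), Minkowski and Cauchy–Schwarz inequalities now bound the increments of $J$ in $L^k$ by $C\Theta d^{1/2}$. Kolmogorov's criterion applies because $\frac12-\frac3k>\frac25$.

(b) Use (a), the identity $J(0,\cdot)=0$, Markov's inequality and a union bound. Temperedness follows by Borel–Cantelli.

(c) We have $\sup_t\|J(t,\pm a)\|_2\to0$. With the uniform Hölder bound in (a), the supremum over $t$ therefore tends to zero in probability.

(d) By the stochastic Fubini theorem, $\langle\mathcal HJ,\phi\rangle=\iint f\phi+\iint g\phi\,dW$ almost surely, for each test function $\phi$. The stochastic integral vanishes almost surely on the event $\iint g^2\phi^2=0$. Apply this to a countable dense family of test functions in each rational rectangle. ∎

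We write
$$\mathcal Hw=f+g\dot W$$
to mean that $w$ is continuous and adapted on $[0,T]\times\mathbb R$, $g$ is moderate, $f$ is almost surely locally bounded, and $\mathcal H(w-J(0,g))=f$ almost surely in distributions.

## 3. Moment bounds

**Proposition 3.1.** *Under (H2) alone, every solution with bounded initial value satisfies*
$$\sup_x\Big\|\sup_{t\le T,\,|y-x|\le1}|u(t,y)|\Big\|_k\le C(k,T,A,\varsigma,\|u_0\|_\infty)\qquad\text{for all }k\ge1.$$

*Proof.* We prove the bound up to a time $T_0$ that depends only on $A$ (or up to $T$, if $T<T_0$). We allow $u_0$ to be $\mathcal F_0$-measurable, with $\sup_x\|\sup_{|y-x|\le1}|u_0(y)|\|_k<\infty$ for all $k$. The proposition then follows by restarting at $T_0,2T_0,\dots$. By translation it suffices to consider $x=0$. The Gaussian tails of $p_t$ give
$$\sup_x\Big\|\sup_{t\le1,\,|y-x|\le1}|P_tu_0(y)|\Big\|_k\le C_k. \tag{3.1}$$

Fix $k\ge40$. For $N\ge3$ put $\omega(y)=Ne^{|y|}$, $l=\log\omega$, and
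$$\tau=\inf\{t>0:\ |u(t,y)|>\omega(y)\text{ for some }y\}.$$
For $0<t\le\tau$, (H2) gives
$$|b(u)|\le2Al\,(1+|u|),\qquad|\sigma(u)|\le\varepsilon_Nl^{1/4}(1+|u|),$$
where $\varepsilon_N=\sup_{\xi\ge N}\varsigma(\xi)(\log\xi)^{-1/4}\to0$.

For $t>0$ let $\phi(t,y)=\|(1+|u(t,y)|)1_{t\le\tau}\|_k$. Then $\phi\le2\omega$. By BDG, $\phi\le C_0+\mathcal K\phi$, where $C_0=1+C_k$ and
$$\mathcal K\phi(t,x)=2A\int_0^t\!\!\int p_{t-s}(x-y)\,l(y)\phi(s,y)\,dy\,ds+2\sqrt k\,\varepsilon_N\Big(\int_0^t\!\!\int p_{t-s}^2(x-y)\,l(y)^{1/2}\phi(s,y)^2\,dy\,ds\Big)^{1/2}.$$
The operator $\mathcal K$ is monotone, subadditive and positively homogeneous.

Let $\lambda\ge1$, $T_0=1/(4\lambda)$ and $a\in\{0,1\}$. For $s\le t\le T_0$,
$$l(y)\le l(x)e^{|x-y|},\qquad\omega(y)^{a+\lambda s}\le\omega(x)^{a+\lambda t}e^{-\lambda l(x)(t-s)}e^{2|x-y|}.$$
Also $\int_0^\infty le^{-\lambda ls}ds=1/\lambda$ and $\int_0^\infty(l/s)^{1/2}e^{-2\lambda ls}ds=(\pi/2\lambda)^{1/2}$. Hence, with an absolute constant $C_*$,
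$$\mathcal K(\omega^{a+\lambda t})\le C_*\big(A/\lambda+\sqrt k\,\varepsilon_N\big)\,\omega^{a+\lambda t}.$$
Choose $\lambda=1+4C_*A$. For $N\ge N_0(k,\varsigma)$ the prefactor is at most $\frac12$. Induction gives $\phi\le2C_0\omega^{\lambda t}+2^{1-n}\omega^{1+\lambda t}$ for every $n\ge0$. Thus $\phi\le2C_0\omega^{1/4}$ for $t\le T_0$.

Let $\hat X=J(b(u)1_{t\le\tau},\sigma(u)1_{t\le\tau})$, which equals $u-P_tu_0$ for $t\le\tau$. Its integrands have $L^k$ norm at most $C\omega^{1/2}$, with $C$ independent of $N$. For $j\in\mathbb Z$ let $\Xi_j$ be the sum of the suprema of $|P_tu_0|$ and $|\hat X|$ on $[0,T_0]\times[j-1,j+1]$. By Lemma 2.1(a) and (3.1), $\|\Xi_j\|_k\le C\omega(j)^{1/2}$.

Suppose $\tau<T_0$. Then there are $t_n\to\tau$ and $y_n$ with $|u(t_n,y_n)|>\omega(y_n)$. The $y_n$ are bounded because $u$ is tempered. Passing to a limit point and using the continuity of $u-P_tu_0$, we find $j$ with $\Xi_j\ge\omega(j)/e$. Therefore
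$$\mathbb P\Big(\sup_{0<t\le T_0,\,|y|\le1}|u|>eN\Big)\le\mathbb P(\tau<T_0)\le C\sum_j\omega(j)^{-k/2}\le CN^{-k/2}.$$
Since $k$ is arbitrary, all moments are bounded. ∎

## 4. A pathwise maximum principle

We need a maximum principle on random sets that need not be adapted.

The *cylinder* with vertex $(t,x)$ and radius $r>0$ is $Q_r=[t-r^2,t]\times[x-r,x+r]$. For a compact set $D$, let $\partial_pD$ be the set of points of $D$ that are not the vertex of any cylinder contained in $D$. For a rectangle, this is the bottom and the two sides.

**Lemma 4.1.** *Let $\mathcal Hw=f+g\dot W$. Almost surely, there do not exist a cylinder $Q\subset[0,T]\times\mathbb R$ and constants $\varepsilon>0$, $\Lambda\ge1$ such that:*

* *$w\ge0$ on $Q$, and $w=0$ at the vertex;*
* *$f\ge\varepsilon$ and $|g|\le\Lambda w$ a.e. on $Q$.*

*Proof.* For $j\ge0$ let $Z_j=J(0,g1_{|g|\le2^{-j}})$. By Lemma 2.1(a) and Borel–Cantelli, almost surely the $\frac25$-Hölder seminorm of $Z_j$ on each compact set is $O(2^{-29j/30})$. By Lemma 2.1(d), almost surely $\mathcal H(w-Z_j)=f$ on every open set where $|g|\le2^{-j}$ a.e. Fix a sample point with these properties. The rest of the proof is deterministic.

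Suppose $Q$ exists, with vertex $a_0$. For small $r$, let $Q_r\subset Q$ be the cylinder with vertex $a_0$, and put
$$\mu(r)=r^2+\sup_{Q_r}w.$$
Choose $j$ with $\Lambda\mu(r)\le2^{-j}<2\Lambda\mu(r)$, and let $\zeta=Z_j-Z_j(a_0)$. Since $\mu(r)\ge r^2$, on $Q_r$ we have
$$|\zeta|\le C\mu(r)^{29/30}r^{2/5}\le\Delta_r:=Cr^{1/3}\mu(r).$$
The function $w-\zeta+\Delta_r$ is continuous and nonnegative on $Q_r$, and $\mathcal H(w-\zeta+\Delta_r)=f$ in the interior. Write
$$w-\zeta+\Delta_r=\varphi+V,$$
where $\mathcal HV=f$ and $V=0$ on $\partial_pQ_r$. Then $\varphi$ is caloric, and
$$0\le\varphi\le\mu(r)+2\Delta_r,\qquad0\le V\le Cr^2,\qquad V(a_0)\ge c\varepsilon r^2 .$$
Evaluating the decomposition at $a_0$ gives
$$\varphi(a_0)+c\varepsilon r^2\le Cr^{1/3}\mu(r). \tag{4.1}$$

Rescale $\varphi/\mu(r)$ to the unit cylinder. As $r\to0$ we obtain uniformly bounded nonnegative caloric functions whose values at the vertex tend to zero. By interior estimates they are precompact, locally uniformly away from the parabolic boundary. By the strong maximum principle every limit is zero.

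Hence $\varphi\le\mu(r)/8$ on $Q_{r/2}$ for all small $r$. Since $w\le\varphi+V$, we get
$$\mu(r/2)\le\mu(r)/8+Cr^2.$$
It follows that $\mu(r)=O(r^2)$ along $r=2^{-n}$. Then (4.1) gives $c\varepsilon r^2\le Cr^{7/3}$ along this sequence, a contradiction. ∎

**Proposition 4.2 (maximum principle).** *Let $\mathcal Hw=f+g\dot W$. Almost surely, the following holds for every compact $D\subset[0,T]\times\mathbb R$ and every $\Lambda<\infty$. If $w\ge0$ on $\partial_pD$, and*
$$f\ge-\Lambda|w|,\quad|g|\le\Lambda|w|\qquad\text{a.e. on }D\cap\{w<0\},$$
*then $w\ge0$ on $D$.*

*Proof.* It suffices to fix positive integers $\Lambda,n$ and to treat all $D\subset\{|x|\le n\}$. Let $S=g/w$ on $\{w<0,\ |g|\le\Lambda|w|,\ |x|\le n\}$, and $S=0$ elsewhere. Let $Y$ solve the Lipschitz equation
$$Y=1+J(1+\Lambda|Y|,\,SY).$$

We first show that $Y>0$. Since $Y\ge1+J(0,SY)$, Lemma 2.1(c) gives arbitrarily large $a$ with $Y>0$ on $[0,T]\times\{\pm a\}$. An earliest zero of $Y$ in $[0,T]\times[-a,a]$ would contradict Lemma 4.1.

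For rational $\varepsilon>0$ put $w_\varepsilon=w+\varepsilon Y$. It is positive on $\partial_pD$. Suppose it is not positive on all of $D$, and take a point of $D\cap\{w_\varepsilon\le0\}$ with the smallest time coordinate. This point is the vertex of a cylinder $Q\subset D$ on which $w_\varepsilon\ge0$, and $w_\varepsilon$ vanishes at the vertex.

At the vertex $w=-\varepsilon Y<0$, so after shrinking $Q$ we have $w<0$ on $Q$. Almost everywhere on $Q$, the noise coefficient of $w_\varepsilon$ is then $Sw_\varepsilon$, and its drift is
$$f+\varepsilon+\varepsilon\Lambda Y\ge\varepsilon+\Lambda w_\varepsilon\ge\varepsilon.$$
This contradicts Lemma 4.1. Let $\varepsilon\downarrow0$. ∎

## 5. Propagation of lower bounds

From now on we use the scales
$$\eta=\exp(-R^{1/3}),\qquad\rho=R^{-2/5},\qquad r=R^{-1/12},\qquad h=r^{1/3}.$$

In this section $\Lambda$ is a fixed constant, independent of $R$, and $z$ is any field with
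$$\mathcal Hz=F+q/R+G\dot W,$$
where $F,G,q$ are predictable and $0\le q\le1$. All estimates are uniform over such fields.

Call a point *tame* if, at that point, $z\ge1$ or $|F|\vee|G|\le\Lambda|z|$. A set is tame if all its points are. Define $(B,S)=(F/z,G/z)$ where $z\neq0$ and $|F|\vee|G|\le\Lambda|z|$, and $(B,S)=(0,0)$ elsewhere. These fields are predictable and bounded by $\Lambda$, and
$$F=Bz,\quad G=Sz\qquad\text{at tame points where }z<1. \tag{5.1}$$

**Lemma 5.1 (barriers).** *Let $\delta\in\{r,\rho\}$. Let $s\in[0,T]$, $m>0$ and a compact interval $I$ of length at most $2$ be deterministic, and put $\Box=[s,(s+2\delta^2)\wedge T]\times I$. Let $\psi$ be continuous and adapted, with $\mathcal H\psi$ locally bounded. Assume that on $\Box$,*
$$|\psi|\le2,\qquad m\psi\le1,\qquad m\mathcal H\psi\le q/R\ \text{ a.e.}$$
*Then w.o.p., uniformly in these choices, the following holds for every rectangle $D=[s,t]\times I\subset\Box$. If $D$ is tame and $z\ge m\psi$ on $\partial_pD$, then $z\ge m(\psi-\delta^{1/3})$ on $D$.*

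*Proof.* Put $\Psi=\psi-\frac12\delta^{1/3}+E$, where $E$ solves the affine equation
$$E=J(1_\Box B\Psi,\,1_\Box S\Psi).$$
The integrands are uniformly moderate, with bounds depending only on $\Lambda$ and $T$. Since $E(s,\cdot)=0$, Lemma 2.1(a) gives $\|\sup_\Box|E|\|_k\le C_k\delta^{2/5}$. Hence w.o.p.
$$\psi-\delta^{1/3}\le\Psi\le\psi\quad\text{on }\Box.$$

Let $w=z-m\Psi$. It is nonnegative on $\partial_pD$. On $D\cap\{w<0\}$ we have $z<1$. By (5.1), on that set the noise coefficient of $w$ is $Sw$, and its drift is $Bw+q/R-m\mathcal H\psi\ge-\Lambda|w|$. Proposition 4.2 gives $w\ge0$ on $D$. ∎

A *cell* is a set $\mathcal C=(s,s+r^2]\times[y,y+r)$ with *corner* $(s,y)\in r^2\mathbb Z_{\ge0}\times r\mathbb Z$. Set $q=0$ after time $T$. Call $\mathcal C$ *active* if
$$\iint_{\mathcal C}q\ge r^{13/4}.$$
The *tube* around a path $\gamma:[s,t]\to\mathbb R$ is the set $\{(t',x):s\le t'\le t,\ |x-\gamma(t')|\le2\sqrt r\}$.

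**Lemma 5.2.** *W.o.p., all the following statements hold simultaneously. All times lie in $[0,T]$.*

*(a) (Screening.) Let $s\in\rho^2\mathbb Z$, $s\le t\le s+\rho^2$, and $[j,j+1]\subset[-R,R]$ with $j\in\mathbb Z$. Suppose that $[s,t]\times[j,j+1]$ is tame, that $z\ge-R$ on it, and that $z\ge0$ on its bottom. Then $z\ge-\eta^2$ on $[s,t]\times[j+\frac14,j+\frac34]$.*

*(b) (Transport.) Let $m\in\{\eta,R^{-2}\}$ and let $(s,y)$ be a corner. Let $\gamma:[s,t]\to[-2R,2R]$ be $r^{-1}$-Lipschitz with $\gamma(s)=y$, and assume that $\gamma$ is constant or $t\ge s+r^2$. Suppose that the tube around $\gamma$ is tame, that $z\ge-m\exp(-R^{1/4})$ on it, and that $z(s,\cdot)\ge m$ on $[y-r,y+r]$. Then $z(t,\gamma(t))>0$.*

*(c) (Creation.) Let $(s,y)$ be the corner of an active cell, with $|y|\le2R$. Suppose that $[s,s+2r^2]\times[y-\sqrt r,y+\sqrt r]$ is tame and that $z\ge-R^{-2}$ on it. Then $z(s+2r^2,\cdot)\ge R^{-2}$ on $[y-r,y+r]$.*

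*Proof.* We apply Lemma 5.1 to the polynomially many choices listed below, with $|y|\le3R$. On the intersection of the resulting events, the argument is deterministic.

(a) Take $\delta=\rho$, $s\in\rho^2\mathbb Z$, $y\in\rho\mathbb Z$, $I=[y-3\rho,y+3\rho]$, and $m=2^{-i}R$ with $0\le i\le1/\rho$. Use the caloric function
$$\psi(t',x)=-\frac{t'-s+(x-y)^2}{9\rho^2}.$$
It is at most $0$ on the bottom and at most $-1$ on the sides. Since $\frac29+\rho^{1/3}\le\frac12$, we obtain the following implication. If $[s,t]\times I$ is tame, $z\ge-m$ on it, and $z\ge0$ on its bottom, then $z\ge-m/2$ on $[s,t]\times[y-\rho,y+\rho]$.

By induction, during $[s,t]$ we have $z\ge-2^{-i}R$ at all points of $[j,j+1]$ at distance at least $4i\rho$ from its endpoints. Take $i=\lfloor1/(16\rho)\rfloor$. Then $2^{-i}R\le\eta^2$, because $\frac25>\frac13$.

(b) Fix a smooth $\phi$ with $0\le\phi\le1_{[-1,1]}$ and $\phi(0)=1$, and put $\Phi(\theta,\xi)=P_{\theta\vee0}\phi(\xi)$. Let $4\kappa>0$ be the minimum of $\Phi$ on
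$$([0,2]\times\{0\})\cup([1,2]\times[-3,3]).$$
Take $\delta=r$, any corner $(s',y')$, $I=[y'-\sqrt r,y'+\sqrt r]$, and any amplitude $m_i=\kappa^im$ with $0\le i\le T/r^2$. Use
$$\psi(t',x)=\Phi\big((t'-s')/r^2,\ (x-y')/r\big)-2\kappa .$$
On $\{s'\}\times[y'-r,y'+r]$ we have $\psi\le1$. On the rest of the parabolic boundary, $\psi\le-\kappa$ for large $R$.

This gives the following implication. Suppose $D=[s',t'']\times I\subset\Box$ is tame, $z\ge-\kappa m_i$ on $D$, and $z(s',\cdot)\ge m_i$ on $[y'-r,y'+r]$. Then
$$z\ge m_{i+1}\quad\text{on }D\cap\big(\{x=y'\}\cup\{t'\ge s'+r^2,\ |x-y'|\le3r\}\big). \tag{5.2}$$

For $s_i=s+ir^2\le t$, let $y_i$ be a point of $r\mathbb Z$ nearest to $\gamma(s_i)$. Then $|y_{i+1}-y_i|\le2r$, and $|\gamma-y_i|\le3r$ on $[s_i,s_{i+2}\wedge t]$. So the rectangles $[s_i,s_{i+2}\wedge t]\times[y_i-\sqrt r,y_i+\sqrt r]$ lie in the tube. Also $\kappa m_i\ge m\exp(-R^{1/4})$, since $i\le TR^{1/6}$.

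Applying (5.2) successively to these rectangles gives $z>0$ along $\gamma$ from time $s+r^2$ onward. If $\gamma$ is constant, it gives $z>0$ from time $s$ onward.

(c) For each cell $\mathcal C$ with corner $(s,y)$, take $\delta=r$, $I=[y-\sqrt r,y+\sqrt r]$, $m=r^2/R$, and
$$\psi=r^{-2}J(q1_{\mathcal C},0)-2r .$$
Then $|\psi|\le1$ and $m\mathcal H\psi\le q/R$. The first term of $\psi$ vanishes on the bottom and is at most $e^{-c/r}\le r$ on the sides. So $m\psi\le-r^3/R\le-R^{-2}$ on the parabolic boundary.

At time $s+2r^2$ and for $|x-y|\le r$, the heat kernel from any point of $\mathcal C$ is at least $c/r$. If $\mathcal C$ is active, Lemma 5.1 therefore gives
$$z(s+2r^2,x)\ge\frac{r^2}R\big(cr^{1/4}-2r-r^{1/3}\big)\ge R^{-2}.\qquad∎$$

## 6. Trapping solutions between two truncated solutions

Put
$$b_R(t,x,u)=1_{|x|\le R}\,b(t,x,\pi_Ru),\qquad\sigma_R(t,x,u)=1_{|x|\le R}\,\sigma(t,x,\pi_Ru).$$
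These coefficients are bounded and globally Lipschitz in $u$, with constant $L_R$. They also satisfy (H1) and (H2) with the original constants. Let $u_R^\pm$ be the corresponding solutions with initial values $u_0\pm\eta$.

**Proposition 6.1.** *As $R\to\infty$,*
$$\inf_{u\in\mathcal U_R}\mathbb P\big(u_R^-\le u\le u_R^+\text{ on }[0,T]\times[-R/2,R/2]\big)\to1,$$
*at a rate depending only on the data.*

*Proof.* Let $z=u_R^+-u$; the argument for $u-u_R^-$ is identical. Then $z(0,\cdot)=\eta$ and $\mathcal Hz=F+G\dot W$, where $F$ and $G$ are the differences of the coefficients evaluated along the two solutions. By Proposition 3.1, w.o.p. both solutions are bounded by $R$ on $[0,T]\times[-R,R]$. In that case
$$|F|\vee|G|\le L_R|z|\quad\text{on }[0,T]\times[-R,R]. \tag{6.1}$$

Fix $K\ge1$. We use Section 5 with $\Lambda=L_K$ and $q=0$. For $j\in\mathbb Z$, call $[j,j+1]\subset[-R,R]$ a *corridor* if both solutions are bounded by $K$ on $[0,T]\times[j,j+1]$. For $R\ge2K$, this strip is tame and $z\ge-R$ on it.

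By Proposition 3.1, each unit interval fails to be a corridor with probability at most $C/K$. Apply Markov's inequality to the number of failures. With probability at least $1-C'/K$, each of $[R/2,R]$ and $[-R,-R/2]$ contains at least $R/6$ corridors. Work on this event, intersected with (6.1) and the event of Lemma 5.2.

Let $n=\lceil T/\rho^2\rceil=\lceil TR^{4/5}\rceil\le R/6$. Choose distinct corridors $I_1^\pm,\dots,I_n^\pm$ in $\pm[R/2,R]$, ordered from the outside inward. Let $c_i^\pm\in r\mathbb Z$ be within $r$ of the midpoint of $I_i^\pm$. Put $c_0^\pm=\pm R$ and $t_i=(i\rho^2)\wedge T$. We claim that
$$z\ge0\quad\text{on }[0,t_i]\times[c_i^-,c_i^+],\qquad 0\le i\le n. \tag{6.2}$$

This is clear for $i=0$. Assume it for $i-1$, so that $z\ge0$ on $[0,t_{i-1}]\times I_i^\pm$. Lemma 5.2(a) then gives $z\ge-\eta^2$ on the middle half of $I_i^\pm$ up to time $t_i$.

Since $\eta^2\le\eta\exp(-R^{1/4})$, Lemma 5.2(b) applies with $m=\eta$ to the constant paths started at $(0,c_i^\pm)$. Thus $z(t,c_i^\pm)>0$ for all $t\le t_i$. Proposition 4.2 and (6.1) now give (6.2) for $i$.

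The case $i=n$ covers $[0,T]\times[-R/2,R/2]$. Let $R\to\infty$ and then $K\to\infty$. ∎

## 7. A small shift of the noise reverses the order

Let $v$ solve the Lipschitz equation
$$v=P_tu_0-\eta+J\big(b_R(v)+q/R,\ \sigma_R(v)\big),\qquad q=|\sigma_R(v)|\wedge1. \tag{7.1}$$
From now on, active cells refer to this $q$. Put
$$X=v-P_tu_0,\qquad M(t,x)=\max_{s\le t}|X(s,x)|.$$
The function $M$ is continuous and nondecreasing in $t$, and $M(0,\cdot)=\eta$.

The coefficients in (7.1) satisfy (H2) with $A+1$ in place of $A$. By Proposition 3.1 the integrands are therefore uniformly moderate. Since $M$ inherits the modulus of continuity of $X$, Lemma 2.1(b) shows that w.o.p., on $\Sigma$,
$$|X|\le R/2,\qquad|M(t,x)-M(t',x')|\le1\ \text{ whenever }\ |t-t'|\vee|x-x'|\le2h. \tag{7.2}$$

**Lemma 7.1 (peaks require noise).** *There is $K_0\ge1$, depending only on the data, such that w.o.p. the following holds. Whenever $|x|\le2R$ and $M(t,x)>K_0$, some active cell meets $[0,t]\times[x-1/h,x+1/h]$.*

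*Proof.* We first show that the noise from inactive cells is negligible. On the cell with corner $(s,y)$ define
$$\hat g(t,x)=\sigma_R(t,x,v(t,x))\,1\Big\{\int_s^t\!\!\int_y^{y+r}q<r^{13/4}\Big\}.$$
This field is predictable and uniformly moderate, and it equals $\sigma_R(v)$ on every inactive cell.

The function $\hat q=|\hat g|\wedge1$ has average at most $r^{1/4}$ on every cell. Hence
$$\int_0^T\!\!\int e^{-|x-y|}\hat q(s,y)\,dy\,ds\le Cr^{1/4}.$$
Since $\hat g^2\le\hat q^{1/5}(1+|\hat g|)^2$, Hölder's inequality gives
$$\int_0^t\!\!\int p_{t-s}^2(x-y)\,\hat g^2\,dy\,ds\le Cr^{1/20}\Big(\int_0^t\!\!\int p_{t-s}^{5/2}(x-y)\,e^{|x-y|/4}(1+|\hat g|)^{5/2}\,dy\,ds\Big)^{4/5}.$$
The last kernel is integrable, because its spatial integral is $O((t-s)^{-3/4})$. By BDG, $\hat Z=J(0,\hat g)$ satisfies $\|\hat Z(t,x)\|_k\le C_kr^{1/40}$ for every $k$. A union bound over a grid of mesh $1/R$, together with Lemma 2.1(b), shows that w.o.p. $|\hat Z|\le1$ on $\Sigma$.

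Work on this event and on (7.2). Suppose that no active cell meets $D=[0,t]\times[x-1/h,x+1/h]$, and put $V=X-\hat Z$. Then $|V|\le R$ on $D$, and $|V(0,\cdot)|=\eta$. By Lemma 2.1(d), $\mathcal HV=b_R(v)+q/R$ inside $D$. Since $|v|\le|V|+1+\|u_0\|_\infty$, we have there
$$|\mathcal HV|\le A_1(e+|V|)\log(e+|V|),$$
with $A_1$ depending only on the data.

Put $\lambda=4A_1+2$ and
$$\Gamma(s,y)=\exp\big(e^{\lambda s}\chi(y)\big),\qquad\chi(y)=2+h^2(y-x)^2\log R .$$
Then $\Gamma\ge e^2$, and $\Gamma>|V|$ on $\partial_pD$. On $D$, the derivatives $\chi'$ and $\chi''$ tend to zero uniformly as $R\to\infty$. So for large $R$,
$$\mathcal H\Gamma\ge(\lambda-1)\Gamma\log\Gamma\ge1+A_1(e+\Gamma)\log(e+\Gamma).$$

Suppose $|V|=\Gamma$ somewhere in $D$, and take an earliest such point. On a cylinder with that vertex, one of the functions $\Gamma\pm V$ is nonnegative, satisfies $\mathcal H(\Gamma\pm V)\ge1$, and vanishes at the vertex. This contradicts the classical maximum principle.

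Hence $|V|<\Gamma$ on $D$. Taking $y=x$ gives $M(t,x)\le K_0:=1+\exp(2e^{\lambda T})$. ∎

**Proposition 7.2.** *W.o.p., $u_R^+\le v+3R\eta$ on $\Sigma$.*

*Proof.* Let $z=v-u_R^+$. Then $z(0,\cdot)=-2\eta$ and $\mathcal Hz=F+q/R+G\dot W$, where
$$F=b_R(v)-b_R(u_R^+),\qquad G=\sigma_R(v)-\sigma_R(u_R^+).$$
We have $|F|\vee|G|\le L_R|z|$ everywhere. Put $K=K_0+2$, and use Section 5 with $\Lambda=L_{K+3+\|u_0\|_\infty}$. The fields $F,G,q,B,S$ all vanish for $|x|>R$.

Let $Y$ solve $Y=1+J(BY,SY)$. It is uniformly moderate, because $\Lambda$ does not depend on $R$. So w.o.p. $Y\le R$ on $\Sigma$. By Lemma 2.1(c) and Proposition 4.2, $Y\ge0$ everywhere. Work on the event where these facts, (7.2), and the conclusions of Lemmas 5.2 and 7.1 all hold.

Let $t_*$ be the largest $t\le T$ such that $z\ge-4R\eta$ on $[0,t]\times[-3R,3R]$. For large $R$,
$$4R\eta\le R^{-2}\exp(-R^{1/4})\le1 . \tag{7.3}$$
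Consider a point of $\Sigma$ with $t\le t_*$, $M\le K+2$ and $z<1$. There $|z|\le1$, so both $|v|$ and $|u_R^+|$ are at most $K+3+\|u_0\|_\infty$. Consequently,
$$\Sigma\cap\{t\le t_*,\ M\le K+2\}\ \text{ is tame.} \tag{7.4}$$

**Step 1. If $t_0\le t_*$, $|x_0|\le2R$ and $M(t_0,x_0)=K$, then $z(t_0,x_0)>0$.**

We construct, backward in time, a path from $(t_0,x_0)$ to the corner of an active cell, along which $M\le K+1$.

Suppose we have reached $(t_j,x_j)$, with $M(t_j,x_j)=K$ and $|x_j|\le2R$. By (7.2), $t_j>2h$ and $M(t_j-2h,x_j)\ge K-1>K_0$. Lemma 7.1 provides an active cell whose corner $(s,y)$ satisfies
$$s\le t_j-2h,\qquad|y-x_j|\le2/h.$$
Since $q=0$ for $|x|>R$, we also have $|y|\le R+r$. Let $I$ be the closed segment between $x_j$ and $y$. There are two cases.

* *Case 1: $M(t_j-h,\cdot)<K$ on $I$.* Go in a straight line from $(t_j,x_j)$ to $(t_j-h,y)$, then vertically down to $(s,y)$, and stop. On the first piece $M\le K+1$ by (7.2). On the second, $M<K$ by monotonicity in time.

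* *Case 2: otherwise.* Let $t_{j+1}=t_j-h$, and let $x_{j+1}$ be the point of $I$ nearest to $x_j$ with $M(t_{j+1},x_{j+1})\ge K$. We have $M(t_{j+1},x_j)\le K$ by monotonicity. By continuity, $M(t_{j+1},x_{j+1})=K$, and $M(t_{j+1},\cdot)\le K$ between $x_j$ and $x_{j+1}$. Go in a straight line to $(t_{j+1},x_{j+1})$. On this line $M\le K+1$ by (7.2). Then repeat the construction.

Each repetition lowers the time by $h$, so Case 1 eventually occurs.

Read forward in time, the result is a path $\gamma$ in $[-2R,2R]$ from the corner $(s,y)$ of an active cell to $(t_0,x_0)$. It is constant for an initial time of at least $h\ge2r^2$, and it continues for at least $h$ more after that. Its speed is at most $2/h^2\le1/r$.

Since $\sqrt r\le h$, (7.2) gives $M\le K+2$ on the tube around $\gamma$. The tube is therefore tame by (7.4), and $z\ge-4R\eta$ on it. By (7.3), Lemma 5.2(c) applies and gives $z(s+2r^2,\cdot)\ge R^{-2}$ on $[y-r,y+r]$. Lemma 5.2(b), started at $(s+2r^2,y)$ with $m=R^{-2}$, then gives $z(t_0,x_0)>0$.

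**Step 2. $z\ge0$ on the compact set $D=\{t\le t_*,\ |x|\le2R,\ M\ge K\}$.**

By Lemma 7.1, all points of $D$ have $|x|\le R+2/h<2R$. They also have $t>0$. Thus every point of $D$ with $M>K$ is the vertex of a cylinder contained in $D$. So $\partial_pD\subset\{M=K\}$, and $z>0$ there by Step 1. Apply Proposition 4.2 with the constant $L_R$, whose size is irrelevant.

**Step 3. Conclusion.**

By Step 2, at any point with $t\le t_*$ and $z<0$ we have either $|x|>R$ or $M<K$. In both cases the point is tame, so $F=Bz$ and $G=Sz$ there.

Let $w=z+3\eta Y$. On $\{t\le t_*,\ w<0\}$ we have $z<0$, because $Y\ge0$. On this set, therefore, $w$ has drift $Bw+q/R$ and noise coefficient $Sw$. Also $w(0,\cdot)=\eta$, and by Lemma 2.1(c), $w>0$ on $[0,T]\times\{\pm a\}$ for arbitrarily large $a$.

Proposition 4.2 gives $w\ge0$ for $t\le t_*$. Hence
$$z\ge-3R\eta\quad\text{on }[0,t_*]\times[-3R,3R].$$
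By continuity and the maximality of $t_*$, this forces $t_*=T$. ∎

## 8. Proofs of the main results

### Proof of Theorem 2

Let $\vartheta=q/(R\,\sigma_R(v))$, with $\vartheta=0$ where $\sigma_R(v)=0$. This field is predictable and $|\vartheta|\le R^{-1}1_{|x|\le R}$. Thus $\iint\vartheta^2\le2T/R$, and Novikov's condition holds. Put
$$\mathcal E=\exp\Big(-\iint\vartheta\,dW-\tfrac12\iint\vartheta^2\Big).$$
By Girsanov's theorem [DZ, Theorem 10.14], $\dot W+\vartheta$ is a white noise under the probability measure $\mathcal E\,d\mathbb P$. With respect to this noise, (7.1) is exactly the equation for $u_R^-$. So the law of $v$ under $\mathcal E\,d\mathbb P$ is the law of $u_R^-$ under $\mathbb P$.

Moreover $\mathbb E\,\mathcal E^2\le e^{2T/R}$, so $\mathbb E|\mathcal E-1|\le(e^{2T/R}-1)^{1/2}\to0$. Together with Proposition 7.2, this gives, uniformly for $(t,x)\in\Sigma$,
$$\mathbb E\arctan u_R^+(t,x)\le\mathbb E\arctan v(t,x)+o(1)\le\mathbb E\arctan u_R^-(t,x)+o(1).$$

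Now let $u,u'\in\mathcal U_R$ and $|x|\le R/2$. By Proposition 6.1, both $u(t,x)$ and $u'(t,x)$ lie in $[u_R^-(t,x),u_R^+(t,x)]$ with probability $1-o(1)$. Since $\arctan$ is bounded and increasing,
$$\mathbb E\big|\arctan u(t,x)-\arctan u'(t,x)\big|\le\mathbb E\big[\arctan u_R^+(t,x)-\arctan u_R^-(t,x)\big]+o(1)\le o(1).$$
All error terms depend only on the data. The uniform moment bounds of Proposition 3.1 upgrade this to uniform convergence of $u-u'$ to zero in every $L^k$. ∎

### Proof of Theorem 1

*Uniqueness.* Any two solutions belong to $\mathcal U_R$ for every $R$. By Theorem 2 they agree almost surely at each point. By continuity they are indistinguishable.

*Existence.* For $N\ge R$ we have $u_N\in\mathcal U_R$. This remains true after any spatial translation of the equation, and translations do not change the data. By Theorem 2, $(u_N)$ is therefore Cauchy in each norm $\sup_{t,x}\|\cdot\|_k$.

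Choose a subsequence that converges almost surely at each $(t,x)$. Its limit, set to zero where it does not exist, is a moderate field $u$ that is predictable for the filtration of the noise.

At each point, $b(\pi_Nu_N)\to b(u)$ and $\sigma(\pi_Nu_N)\to\sigma(u)$ in probability. These fields are uniformly bounded in $L^4$ by Proposition 3.1, so they also converge in $L^2$. Dominated convergence and the Itô isometry give
$$u=P_tu_0+J(b(u),\sigma(u)).$$
Lemma 2.1 provides a tempered version with the required continuity. The moment bound is Proposition 3.1. ∎

### Proof of Proposition 3

Let $f(t,x)=1_{\{tx\ge1\}}$ and $w=J(f,0)$. Then $w$ is continuous, and $0<w(t,x)\le t$ for $t>0$. Define $b=0$ where $f=0$, and elsewhere put
$$b(t,x,u)=\min\Big\{1,\ \frac{(u-P_tu_0(x))^+}{w(t,x)}\Big\}.$$

As $x\to+\infty$, $P_tu_0(x)\to\infty$ uniformly in $t\le T$. So for $|u|\le n$, the drift vanishes unless $(t,x)$ lies in a compact set of the form $\{0\le t\le T,\ tx\ge1,\ x\le x_n\}$. On that set $w$ is bounded below by a positive constant. Hence (H1) holds.

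Finally, $b(t,x,P_tu_0(x))=0$ and $b(t,x,P_tu_0(x)+w(t,x))=f(t,x)$. Thus both $P_tu_0$ and $P_tu_0+w$ are solutions. ∎

## References

[CFHS] L. Chen, M. Foondun, J. Huang, M. Salins, *Global solution for superlinear stochastic heat equation on $\mathbb R^d$ under Osgood-type conditions*, arXiv:2310.02153.

[CH] L. Chen, J. Huang, *Superlinear stochastic heat equation on $\mathbb R^d$*, Proc. Amer. Math. Soc. 151 (2023), 4063–4078.

[DKZ] R. C. Dalang, D. Khoshnevisan, T. Zhang, *Global solutions to stochastic reaction–diffusion equations with super-linear drift and multiplicative noise*, Ann. Probab. 47 (2019), 519–559.

[DS] R. C. Dalang, M. Sanz-Solé, *Stochastic Partial Differential Equations, Space-Time White Noise and Random Fields*, Springer Monographs in Mathematics.

[DZ] G. Da Prato, J. Zabczyk, *Stochastic Equations in Infinite Dimensions*, Cambridge University Press, 1992.

[FKN1] M. Foondun, D. Khoshnevisan, E. Nualart, *On the well-posedness of stochastic partial differential equations with locally Lipschitz coefficients*, J. Theoret. Probab. 39 (2026), article 23; arXiv:2411.09381.

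[FKN2] M. Foondun, D. Khoshnevisan, E. Nualart, *Instantaneous everywhere-blowup of parabolic SPDEs*, arXiv:2305.08458.

[G] I. Gyöngy, *On non-degenerate quasi-linear stochastic partial differential equations*, Potential Anal. 4 (1995), 157–171.

[GN] N. Guerngar, E. Nane, *Space-time fractional SPDEs with locally Lipschitz coefficients: well-posedness*, arXiv:2511.06541.

[GP] I. Gyöngy, É. Pardoux, *On quasi-linear stochastic partial differential equations*, Probab. Theory Related Fields 94 (1993), 413–425.

[HL] M. Hairer, C. Labbé, *A simple construction of the continuum parabolic Anderson model on $\mathbb R^2$*, Electron. Commun. Probab. 20 (2015).

[LXY] P.-S. Li, J. Xiong, X. Yang, *Pathwise uniqueness for the stochastic heat equation with a 3/4-Hölder diffusion coefficient*, arXiv:2611.26544.

[M] C. Mueller, *On the support of solutions to the heat equation with noise*, Stochastics Stochastics Rep. 37 (1991), 225–245.

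[MN] L. Mytnik, E. Neuman, *Pathwise uniqueness for the stochastic heat equation with Hölder continuous drift and noise coefficients*, arXiv:1405.4630.

[MP] L. Mytnik, E. Perkins, *Pathwise uniqueness for stochastic heat equations with Hölder continuous coefficients: the white noise case*, Probab. Theory Related Fields 149 (2011), 1–96.

[MPS] L. Mytnik, E. Perkins, A. Sturm, *On pathwise uniqueness for stochastic heat equations with non-Lipschitz coefficients*, Ann. Probab. 34 (2006), 1910–1959.

[S1] M. Salins, *Existence and uniqueness for the mild solution of the stochastic heat equation with non-Lipschitz drift on an unbounded spatial domain*, arXiv:2002.02016.

[S2] M. Salins, *Existence and uniqueness of global solutions to the stochastic heat equation with super-linear drift on an unbounded spatial domain*, arXiv:2106.13221.

[Sh] T. Shiga, *Two contrasting properties of solutions for one-dimensional stochastic partial differential equations*, Canad. J. Math. 46 (1994), 415–437.

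[SZ] S. Shang, T. Zhang, *Global well-posedness to stochastic reaction-diffusion equations on the real line $\mathbb R$ with superlinear drifts driven by multiplicative space-time white noise*, arXiv:2106.02879.

[W] J. B. Walsh, *An introduction to stochastic partial differential equations*, Lecture Notes in Math. 1180, Springer, 1986, 265–439.
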